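\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ma}{\mathbf}
\newcommand{\mcal}{\mathcal}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\al}{\alpha}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Sign changes over values of binary forms]{Sign changes of multiplicative functions over values of binary forms}
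\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\in\Z[x_1,x_2]$ be a binary form of any degree, which splits into linear and quadratic factors and is not a constant multiple of a square. We prove that the Liouville function of $F(x_1,x_2)$ takes each sign for a positive proportion of coprime pairs $(x_1,x_2)$. This follows from a rigidity theorem for multiplicative functions of finite order, which also gives unconditional variation of the root number in new families of elliptic curves.
\end{abstract}
\maketitle

\section{Introduction}

Let $h$ be a multiplicative function and let $F\in\Z[x_1,x_2]$ be a binary form. Our subject is cancellation in sums of the type
$$
S(X;h,F):=\sum_{1\leq x_1,x_2\leq X}h(|F(x_1,x_2)|),
$$
from which any zeros of $F$ are omitted. For non-negative $h$ of moderate growth, de la Bret\`eche and Browning \cite{BB}, building on work of Nair \cite{nair}, obtain an upper bound of the expected order for forms of every degree. Results that are sensitive to the large prime factors of $F(x_1,x_2)$ are much scarcer. Thus the asymptotic formulae of Greaves \cite{greaves} and Daniel \cite{daniel} for the divisor function concern forms of degree $3$ and $4$.

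The test case is the Liouville function $\lambda$, where sieve methods meet the parity barrier. The analogue for binary forms of a conjecture of Chowla \cite{chowla} predicts that $S(X;\lambda,F)=o(X^2)$ unless $F$ is a constant multiple of a square. This is classical in degree at most $2$, and is due to Helfgott \cite{h1,h2} in degree $3$. Products of linear forms are covered by work of Green, Tao and Ziegler \cite{GT,GT2,GTZ}. Frantzikinakis and Host \cite{FH} allow a single suitable quadratic factor in addition, and Achenjang and Woo \cite{AW} have recently counted prime values in the same setting. A conjecture on two irreducible quadratic factors is the hypothesis in some of the partition regularity results of Frantzikinakis, Klurman and Moreira \cite{FKM}.

For many quadratic factors, the closest result is due to Ter\"av\"ainen \cite[Theorem~2.3]{T}. He shows that $\lambda$ changes sign infinitely often on the special products $\prod_i((n+c_i)^2+1)$, with distinct $c_i\in\Z$. For a general product of three or more binary quadratic forms, we know of no result in the literature that produces even one sign change. We shall show that both signs occur with positive density, however many such factors there are.

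Some notation is needed to state the general result. A vector $\x\in\Z^2$ is primitive if its coordinates are coprime. By a \emph{box} we mean a non-empty set
\begin{equation}\label{box}
\mcal{B}=\{\x\in\Z^2\cap\mcal{C}:\ \x \mbox{ primitive},\ \x\equiv\ma{b}\bmod{D_0}\},
\end{equation}
where $\mcal{C}\subset\R^2$ is an open sector with vertex at the origin, $\ma{b}\in\Z^2$ and $D_0\in\N$. Let $\mcal{B}(X)$ be the set of $\x\in\mcal{B}$ with $|\x|\leq X$, so that $\#\mcal{B}(X)$ is asymptotic to a positive multiple of $X^2$.

Let $F_1,\ldots,F_k$ be pairwise non-proportional primitive irreducible forms of degree $1$ or $2$. After a unimodular change of variables we may assume that $F_j(1,0)\neq0$. Let $\theta_j$ be a root of $F_j(x,1)$ and put $K_j=\Q(\theta_j)$. Then
$$
\fa_j(\x):=(x_1-\theta_jx_2)(1,\theta_j)^{-1}
$$
is an integral ideal of $K_j$ with norm $|F_j(\x)|$. We ignore the finitely many primitive vectors at which some $F_j$ vanishes. Fix $q\geq 2$, and let $h_j$ be a multiplicative function on the integral ideals of $K_j$, with values in the group $\mu_q$ of $q$th roots of unity. We do not assume complete multiplicativity. Put
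$$
H(\x):=\prod_{j=1}^k h_j(\fa_j(\x)).
$$
An integer of a quadratic field is primitive if no rational prime divides it. We say that $h_j$ is \emph{exceptional} if there exists $D\in\N$ such that $h_j((\al))=1$ for every totally positive integer $\al\equiv1\bmod D$ of $K_j$, where $\al$ is also required to be primitive if $K_j\neq\Q$. Ray class characters are the basic examples. Our main result says that exceptional functions are the only obstruction to cancellation.

\begin{thm}\label{main}
Suppose that at least one of $h_1,\ldots,h_k$ is not exceptional. Then for every box $\mcal{B}$ there exists $\delta>0$ such that
\begin{equation}\label{saving}
\Big|\sum_{\x\in\mcal{B}(X)}H(\x)\Big|\leq(1-\delta)\#\mcal{B}(X)
\end{equation}
for all sufficiently large $X$. If all of $h_1,\ldots,h_k$ are exceptional, then every box contains a box on which $H$ is constant.
\end{thm}

The following consequence is the one that motivated this work.

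\begin{cor}\label{liou}
Let $F\in\Z[x_1,x_2]$ be a binary form whose irreducible factors have degree at most $2$, and which is not a constant multiple of a square. Then for every box $\mcal{B}$, either choice of sign, and all sufficiently large $X$, we have
$$
\#\{\x\in\mcal{B}(X):\ \lambda(|F(\x)|)=\pm1\}\gg_{F,\mcal{B}}X^2.
$$
\end{cor}

These results fall short of Chowla's conjecture, which asserts that each sign has relative density $1/2$, and the method does not reach irreducible factors of degree $3$ or more. In the terminology of \cite{T}, where linear polynomials in one variable are treated, Theorem \ref{main} is a ``99\%'' form of Elliott's conjecture.

A second application concerns the root numbers of the fibres $E_t$ of an elliptic curve $E$ over $\Q(T)$. When $E$ has a place of multiplicative reduction, the results of Helfgott \cite{h3} and Desjardins \cite{desj} assume Chowla's conjecture for the form whose zeros are the multiplicative places. We need no such hypothesis.

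\begin{cor}\label{root}
Let $E$ be an elliptic curve over $\Q(T)$ whose places of bad reduction have degree at most $2$. Suppose that the reduction at each is either multiplicative or potentially good, and is multiplicative at one of them at least. Then each root number $\pm1$ is attained by $E_t$ for a set of $t\in\Q$ of positive lower density, when $\Q$ is ordered by height.
\end{cor}

For example, this applies to $y^2=x(x-a(T))(x-b(T))$, for any quadratic polynomials $a,b$ such that $ab(a-b)$ is a separable sextic. By \cite{DD}, a positive proportion of the fibres in Corollary \ref{root} have odd $p^\infty$-Selmer corank for every prime $p$.

The proof of Theorem \ref{main} has an algebraic part and an analytic part. The algebraic part is an identity, Lemma \ref{identity}, which eliminates all but one of the $k$ factors using only linear substitutions. It shows that if $H$ is almost always constant, then $h_1$ is almost always invariant under a shear $\x\mapsto(x_1+Mx_2,x_2)$. Combining this shear with multiplication in $K_1$, we obtain invariance under a large family of matrices.

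The analytic part rules out such invariance, and may be of independent interest. Let $K$ be a quadratic field, with ring of integers $\fo=\Z[\vt]$ and norm $N$. We use the basis $1,\vt$ to identify $\fo$ with $\Z^2$ and $K_\R=K\otimes\R$ with $\R^2$, and we write $\re z=(z+\bar z)/2$, where the bar denotes conjugation in $K$. Fix $D\in\N$ and let $\mcal{W}$ be the set of primitive $w\in\fo$ with $w\equiv1\bmod D$. For each $w\in\mcal{W}$ there exists $w^*\equiv\vt\bmod D$ with $\det(w,w^*)=1$, and it is unique modulo $Dw\Z$. Hence we may define
$$
\rho(w):=D^{-1}\re(w^*/w)\in\R/\Z.
$$
When $\vt=i$ and $D=1$, these are the familiar fractions $\nu/N(w)$ with $\nu^2+1\equiv0\bmod N(w)$. Let $g$ be a homomorphism from $K^*$ to the unit circle, and let $W$ be a real Lipschitz function with compact support in $K_\R^*$. With $e(x)=e^{2\pi ix}$, put
\begin{equation}\label{deff}
f(n):=\frac1{X^2}\sum_{w\in\mcal{W}}g(w)W(w/X)e(n\rho(w)).
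\end{equation}

\begin{thm}\label{weyl}
Let $C\geq1$ and let $m\geq3$ be square-free and coprime to $D$. Then
$$
\limsup_{X\to\infty}\sum_{\substack{0<|n|\leq CX^2\\ m\mid n}}|f(n)|^2\ll_{\vt,D,W,C}(\log\log m)^{-1/2}.
$$
\end{thm}

The large sieve gives $O(1)$ for this sum, and the point is to obtain a saving while $m$ stays bounded. Theorem \ref{weyl} is thus an analogue, for roots of quadratic congruences, of the theorem of Matom\"aki and Radziwi\l\l\ \cite{MR} on short intervals. We borrow from their work the idea of sorting frequencies by means of a sequence of ranges of primes.

Several other ideas have known sources. The passage to bilinear forms in \S\ref{s:weyl} is that of K\'atai \cite{katai}, and Lemma \ref{hecke} is a standard instance of the equidistribution of Hecke points \cite{COU}. The count of equations and unknowns in Lemma \ref{identity} was suggested by Tamari's proof of the Ore condition for group rings of amenable groups. The step from a linear recurrence to periodicity is used in \cite{CFMRS} and \cite{T}. Finally, Lemma \ref{sl2} adapts a classical argument on generation by elementary matrices, for which see \cite{vas}.

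\section{Preliminaries}\label{pre}

We first deduce the corollaries from Theorem \ref{main}, taking $q=2$. Every narrow ray class contains infinitely many ideals of prime norm. Hence $h_j$ is not exceptional if, for some modulus $D$, we have $h_j((\pi))=-1$ for all totally positive $\pi\equiv1\bmod D$ of prime norm. For Corollary \ref{liou} we write $F=c\prod_jF_j^{e_j}$ and take $h_j(\fa)=\lambda(N\fa)^{e_j}$. Some $e_j$ is odd, and the result follows.

For Corollary \ref{root}, choose a minimal model $y^2=x^3+A(\x)x+B(\x)$, where $t=x_1/x_2$ and $A,B$ are integral forms of degrees $4r$ and $6r$. Let $F_1,\ldots,F_k$ be the irreducible factors of $\Delta=4A^3+27B^2$. Let $S$ be a sufficiently large finite set of primes and suppose that $p\notin S$. The local root number at $p$ is $1$ unless $p\mid\Delta(\x)$. In that case $p$ divides just one $F_j(\x)$, and the part of $\fa_j(\x)$ above $p$ is a power $\fp^n$ of a prime of degree one. We apply Rohrlich's formulae \cite[Propositions 2 and 3]{rohr}. At a potentially good place the local root number depends only on $p$ and $v_p(\Delta(\x))$, and so only on $\fp^n$. At a multiplicative place it is
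$$
-\Big(\frac{6B(\x)}{p}\Big)=-\Big(\frac{6B(\theta_j,1)}{\fp}\Big).
$$
Use these expressions to define $h_j(\fp^n)$, and let $h_j$ be $1$ on the remaining prime powers. By quadratic reciprocity, $h_j$ is not exceptional at a multiplicative place. The global root number is $-H(\x)$ times the local root numbers at the primes of $S$. The latter are locally constant away from $\Delta=0$, by \cite[\S4]{h3}, and so are constant on some box. This proves Corollary \ref{root}.

We now turn to the algebraic facts that we shall need. The first describes the effect of a linear substitution on $H$.

\begin{lem}\label{local}
Let $D_0\in\N$, let $\bt$ be primitive with $\prod_jF_j(\bt)\neq0$, and let $\bt'\in\Q^2$ be linearly independent of $\bt$. Put $\tau_j=(t_1'-\theta_jt_2')/(t_1-\theta_jt_2)$. There exists $D\in\N$ with the following property. If $\x$ is primitive and $D\mid x_2$, then $\y=x_1\bt+x_2\bt'$ is a primitive vector congruent to $x_1\bt$ modulo $D_0$, each $x_1+\tau_jx_2$ is an algebraic integer, and
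$$
H(\y)=H(\bt)\prod_{j=1}^kh_j((x_1+\tau_jx_2)).
$$
\end{lem}

\begin{proof}
Let $D_1\in\N$ be a multiple of $D_0\prod_jF_j(\bt)$ such that $\bt,\bt'$ form a basis of $\Z[1/D_1]^2$. Choose a multiple $D$ of $D_1$ for which $D\bt'/D_1$ and all the $D\tau_j/D_1$ are integral. Modulo $D_1$ we then have $\y\equiv x_1\bt$ and $x_1+\tau_jx_2\equiv x_1$, and $x_1$ is a unit. Hence $\y$ is primitive, and the two factors in $\fa_j(\y)=\fa_j(\bt)(x_1+\tau_jx_2)$ are coprime.
\end{proof}

The second assertion of Theorem \ref{main} follows at once. Take $\bt\in\mcal{B}$ and complete it to a basis $\bt,\bt'$ of $\Z^2$. Let $\x\equiv(1,0)\bmod D$ lie in a narrow sector about $(1,0)$, with $D$ sufficiently divisible. Then $x_1+\tau_jx_2$ satisfies all the conditions imposed on $\al$ in the definition of an exceptional function, whence $H(\y)=H(\bt)$.

Our next result is the identity mentioned in the introduction. Let $\mcal{D}$ be the free $\Z/q\Z$-module on the symbols $[j,\tau]$, with $1\leq j\leq k$ and $\tau\in K_j$. Given an infinite set $\mcal{T}\subset\Q$ containing none of the $\theta_j$, let $\mcal{D}_{\mcal{T}}$ be the submodule generated by the elements
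\begin{equation}\label{rel}
\sum_{j=1}^k\Big[j,\ s+\frac{a}{t-\theta_j}\Big]\qquad(t\in\mcal{T},\ a\in\Q^*,\ s\in\Q).
\end{equation}

\begin{lem}\label{identity}
Suppose that $\Q(\vt)=K_1$. Then there exists $M\in\N$ such that
$$
[1,\vt+M]-[1,\vt]\in\mcal{D}_{\mcal{T}}.
$$
\end{lem}

\begin{proof}
The rational affine maps $\tau\mapsto a\tau+s$ act on $\mcal{D}$ and preserve $\mcal{D}_{\mcal{T}}$. Write $U^s$ for translation by $s$. Then $\mcal{D}/\mcal{D}_{\mcal{T}}$ is a module over the commutative group ring generated by the $U^s$.

Let $Q_j(T)=(T-\theta_j)(T-\bar\theta_j)$, with $\bar\theta_j=\theta_j$ if $\theta_j\in\Q$. Put $r=k^2$, and for $\ba\in\{1,\ldots,k\}^r$ define
$$
A(\ba):=\prod_{i=1}^rQ_{a_i}(t_i)^{-1}.
$$
The $Q_j$ are pairwise coprime, and so the $2k$ functions $1/Q_j(T)$ and $T/Q_j(T)$ are linearly independent over $\Q$. It follows that the rational functions $t_iA(\ba)$ of $t_1,\ldots,t_r$, indexed by the pairs $(i,\ba)$, are linearly independent. Since $\mcal{T}^r$ is Zariski dense, we may fix $t_1,\ldots,t_r\in\mcal{T}$ in such a way that distinct sets of pairs $(i,\ba)$ give distinct values of $\sum t_iA(\ba)$.

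By a \emph{line} in direction $i$ we mean a set of $k$ vectors $\ba$ that agree outside the $i$th coordinate. By a \emph{label} we mean a pair $(j,\ba)$, to which we attach the symbol $E(j,\ba)=[j,-A(\ba)\bar\theta_j]$. Since $1/(t-\theta_j)=(t-\bar\theta_j)/Q_j(t)$, each line $L$ in direction $i$ yields an element
\begin{equation}\label{line}
\sum_{\ba\in L}U^{t_iA(\ba)}E(a_i,\ba)=\sum_{\ba\in L}\big[a_i,\ A(\ba)(t_i-\bar\theta_{a_i})\big]
\end{equation}
of the shape \eqref{rel}, with $t=t_i$, $s=0$ and $a=\prod_{i'\neq i}Q_{a_{i'}}(t_{i'})^{-1}$. Join $L$ to the $k$ labels $(a_i,\ba)$ that occur here. We obtain a bipartite graph whose edges correspond bijectively to the pairs $(i,\ba)$.

There are $rk^{r-1}=k^{r+1}$ lines and the same number of labels. We may therefore choose a minimal non-empty set $\mcal{L}$ of lines having at most $\#\mcal{L}$ neighbours. Every non-empty proper subset of $\mcal{L}$ has more neighbours than elements. Thus $\mcal{L}$ has exactly $\#\mcal{L}$ neighbours, and Hall's marriage theorem provides a perfect matching between the two sets.

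The relations \eqref{line} with $L\in\mcal{L}$ now form a square linear system. Its determinant has one term for each perfect matching. By our choice of the $t_i$, it is a non-empty sum $\sum_\nu\pm U^{s_\nu}$ with distinct exponents $s_\nu$. By Cramer's rule it annihilates, modulo $\mcal{D}_{\mcal{T}}$, every symbol that occurs in the system. One of these is of the form $E(1,\ba)$, and some rational affine map takes it to $[1,\vt]$. This map merely rescales the exponents. We deduce that
$$
P(U^{1/n})[1,\vt]\in\mcal{D}_{\mcal{T}},
$$
for some $n\in\N$ and some non-zero Laurent polynomial $P$ with coefficients in $\{0,\pm1\}$. The ring $(\Z/q\Z)[Y,Y^{-1}]/(P(Y))$ is finite, and so $Y^{nM}=1$ in it for some $M\in\N$. The lemma follows.
\end{proof}

For the rest of this section and the next we adopt the notation of Theorem \ref{weyl}. Implied constants may depend on $\vt$, on $D$ and on any compact sets that are described as fixed. Put $\omega=(\vt-\bar\vt)/2$, so that
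\begin{equation}\label{quot}
v/w=\re(v/w)+\omega\det(w,v)/N(w).
\end{equation}

\begin{lem}\label{roots}
Let $w,w'\in\mcal{W}$ and $X\geq1$, and write $\tilde w=w/X$ and $\tilde w'=w'/X$.
\begin{enumerate}
\item If $\al\in\fo$ and $\al w\in\mcal{W}$, then $N(\al)\rho(\al w)=\rho(w)$.
\item Suppose that $\rho(w')=\rho(w)+j/\ell+z/X^2$, where $j\in\Z$, $z\in\R$ and $\ell\in\N$ is coprime to $D$. Then there is a matrix $\gamma\equiv I\bmod D$, with determinant $1$ and entries in $\ell^{-1}\Z$, such that
$$
\gamma\tilde w=\tilde w',\qquad \gamma\Big(\frac{\omega\tilde w}{N(\tilde w)}\Big)=\frac{\omega\tilde w'}{N(\tilde w')}+Dz\tilde w'.
$$
\item Let $\mcal{K}\subset K_\R^*$ be a fixed compact set. Any arc of length $X^{-2}$ contains $\rho(w)$ for $O(1)$ elements $w\in\mcal{W}\cap X\mcal{K}$. Consequently, for any interval $J$ of length $X^2$ and any $c_w\in\C$, we have
\begin{equation}\label{ls}
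\sum_{n\in J}\Big|\sum_{w\in\mcal{W}\cap X\mcal{K}}c_we(n\rho(w))\Big|^2\ll X^2\sum_w|c_w|^2.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $\al\equiv1\bmod D$. The vector $\al w^*-N(\al)(\al w)^*$ is parallel to $\al w$ and divisible by $D$, and so lies in $D\al w\Z$. It remains to divide by $\al w$ and apply $\re$.

For (2), put $v=w^*+Djw/\ell$ and choose $w'^*$ so that $\re(w'^*/w')=\re(v/w)+Dz/X^2$. By \eqref{quot}, the linear map taking $w,v$ to $w',w'^*$ has the required properties.

If $\ell=1$, $|z|\leq1$ and $\tilde w,\tilde w'\in\mcal{K}$, then $\gamma$ is a bounded integer matrix. This gives the first part of (3), and \eqref{ls} is then the classical large sieve inequality.
\end{proof}

For $y>0$ let
$$
\ma{P}(x,y):=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
$$

\begin{lem}\label{hecke}
Let $\Phi:SL_2(\R)\to\C$ be supported in a fixed compact set, with supremum norm and Lipschitz constant at most $1$. Let $d,l\in\N$ be coprime, with $l$ square-free, let $\ma{A}_0\in M_2(\Z)$ and let $0<y\leq1$. Then there exists $c\in\C$ such that
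$$
\int_J\Big|\sum_{\substack{\ma{A}\equiv\ma{A}_0\bmod d\\ \det\ma{A}=l}}\Phi\big(l^{-1/2}\ma{A}\ma{P}(x,y)\big)-c\Big|\,dx\ll d^2l^{15/16}
$$
for every interval $J$ of length $1$.
\end{lem}

\begin{proof}
We may assume that $\det\ma{A}_0\equiv l\bmod d$. Let $\Gamma$ be the principal congruence subgroup of level $d$, and give $\Gamma\backslash SL_2(\R)$ its invariant probability measure. The matrices $\ma{A}$ form $\sigma(l)=\prod_{p\mid l}(p+1)$ cosets $\Gamma\ma{A}$. Our sum is $\sigma(l)T\phi(\ma{P}(x,y))$, where
$$
\phi(\ma{M})=\sum_{\gamma\in\Gamma}\Phi(\gamma\ma{M}),\qquad T\phi(\ma{M})=\frac1{\sigma(l)}\sum_{\Gamma\ma{A}}\phi(l^{-1/2}\ma{A}\ma{M}).
$$
Here $T$ is the normalised Hecke operator, composed with left translation by an element of $SL_2(\Z)$. We use the standard bound
$$
\Big\|T\phi-\int\phi\Big\|_2\leq\|\phi\|_2\prod_{p\mid l}\frac{p^{3/4}+p^{1/4}}{p+1}\ll l^{-1/5}\|\phi\|_2,
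$$
which is uniform in $d$. On the cuspidal spectrum it is the bound of Gelbart and Jacquet \cite[Theorem 9.3]{GJ} towards the Ramanujan conjecture, while the continuous spectrum is tempered.

The sum defining $\phi$ has $O(1)$ non-zero terms. Hence $\phi$ and $T\phi$ are bounded, and they change by $O(r)$ under right translation by the ball $B_r$ of radius $r=l^{-1/15}$ about the identity. In particular we may assume that $l$ is large. Let $Y>1$ be a small constant multiple of $1/r$.

Suppose that no $SL_2(\Z)$-translate of $x+iy$ has imaginary part exceeding $Y$. Then $\ma{P}(x,y)\in SL_2(\Z)\ma{M}_0$ with $\|\ma{M}_0\|^2\ll Y$, and the only integer matrix in $\ma{M}_0B_rB_r^{-1}\ma{M}_0^{-1}$ is $I$. Thus $\ma{P}(x,y)B_r$ injects into the quotient, where it has measure $\gg(r/d)^3$. Averaging over this set gives
$$
T\phi(\ma{P}(x,y))-\int\phi\ll r+(d/r)^{3/2}l^{-1/5}\ll d^2l^{-1/15}.
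$$
For every other $x$ there is a positive integer $n\leq(yY)^{-1/2}$ such that $nx$ is within $(y/Y)^{1/2}$ of an integer. Such $x\in J$ have measure $O(1/Y)=O(r)$. The lemma follows with $c=\sigma(l)\int\phi$.
\end{proof}

We use this to show that $m\rho(w)$ is equidistributed, down to the scale $m/X^2$, when $w$ is confined to a residue class.

\begin{lem}\label{equi}
Let $Z\geq1$, let $d\leq Z$ be a multiple of $D$, and let $m\leq X$ be square-free and coprime to $d$. Let $W_1$ be supported in a fixed compact subset of $K_\R^*$, with supremum norm and Lipschitz constant at most $Z$. Let $\psi:\R\to\C$ have period $1/m$, mean zero, supremum norm at most $Z$ and Lipschitz constant at most $ZX^2$. Then for any $w_0\equiv1\bmod D$ we have
$$
\frac1{X^2}\sum_{\substack{w\in\mcal{W}\\ w\equiv w_0\bmod d}}W_1(w/X)\psi(\rho(w))\ll Z^8m^{-1/60}.
$$
\end{lem}

\begin{proof}
Put $\eta(x)=\max\{0,1-|x|\}$ and $\delta=m^{-1/60}$. With $w$ running over the same set, let
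$$
\Psi(x):=\frac1{m\delta}\sum_wW_1(w/X)\sum_{j\in\Z}\eta\Big(\frac{X^2}{\delta}\Big(\rho(w)+\frac jm-x\Big)\Big).
$$
The expression to be estimated is $\int_0^1\Psi\psi+O(Z^2\delta)$. Since $\psi$ has mean zero, it suffices to find a constant $c$ with
\begin{equation}\label{Psi}
\int_0^1|\Psi(x)-c|\,dx\ll Z^7\delta^{-2}m^{-1/20}.
\end{equation}

As $j$ runs over $\Z$, the vector $v=mw^*+Djw$ runs over the solutions of $\det(w,v)=m$ with $v\equiv m\vt\bmod D$. Put $\tilde w=w/X$ and $\tilde v=X(v-Dmxw)/m$. Then $\det(\tilde w,\tilde v)=1$ and $\re(\tilde v/\tilde w)=DX^2(\rho(w)+j/m-x)$. Hence $\Psi(x)=m^{-1}\sum_{w,v}\Phi(\tilde w,\tilde v)$, where
$$
\Phi(\tilde w,\tilde v)=\delta^{-1}W_1(\tilde w)\,\eta\big(\re(\tilde v/\tilde w)/(D\delta)\big).
$$
As a function on $SL_2(\R)$, this is supported in a fixed compact set, with supremum norm and Lipschitz constant $O(Z\delta^{-2})$.

We remove the primitivity of $w$ by M\"obius inversion, writing $w=bw_1$ and $m=bl$. The matrix $\ma{A}$ with columns $w_1,v$ has determinant $l$. It is restricted to a set of at most $d^4$ classes modulo $d$, which does not depend on $x$, and
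$$
(\tilde w,\tilde v)=l^{-1/2}\ma{A}\ma{P}(-Dbmx,\ bm/X^2).
$$
Since $bm\leq X^2$ and $Dbm$ is an integer, Lemma \ref{hecke} applies. For a suitable $c$, it bounds the left side of \eqref{Psi} by $O(Z\delta^{-2}d^6m^{-1}\sum_{l\mid m}l^{15/16})$, which is enough.
\end{proof}

\section{Proof of Theorem \ref{weyl}}\label{s:weyl}

In this section implied constants may also depend on $W$ and $C$. For each split prime $p$ that is the norm of a totally positive $\pi\equiv1\bmod D$, choose one such $\pi$, and let $\mcal{P}$ be the resulting set. We always write $p=N(\pi)$ and $p'=N(\pi')$. On multiplying by suitable units, we may suppose that $\pi/\sqrt p$ lies in a fixed compact subset of $K_\R^*$. By the prime ideal theorem for ray classes, the primes $p$ have positive density.

Let $f_\pi(n)$ be the contribution to \eqref{deff} from those $w=\pi\beta$ that are divisible by $\pi$. If $p\mid n$ then $n\rho(\pi\beta)=(n/p)\rho(\beta)$, by Lemma \ref{roots}(1). An application of \eqref{ls} at the scale $X/\sqrt p$ therefore gives
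\begin{equation}\label{mult}
\sum_{\substack{|n|\leq CX^2\\ p\mid n}}|f_\pi(n)|^2\ll p^{-2}\qquad(p\leq X).
\end{equation}
For the remaining frequencies there is cancellation between different primes.

\begin{lem}\label{bil}
Let $P\geq2$ and let $\mcal{Q}$ be a set of $\pi\in\mcal{P}$ with $P<p\leq2P$. Let $m$ be square-free and coprime to $D$, with $P^{1400}\leq m\leq X$. Then
$$
\sum_{\substack{|n|\leq CX^2\\ m\mid n}}\Big|\sum_{\pi\in\mcal{Q},\ p\nmid n}f_\pi(n)\Big|^2\ll\frac1P.
$$
\end{lem}

\begin{proof}
We may discard any $\pi$ with $p\mid m$. Denote the inner sum by $R(n)$, put $Y=\lceil2CX^2\rceil$, and let $c_n=\max\{0,1-|n|/Y\}\overline{R(n)}$. It is enough to bound $\Sigma:=\sum_{m\mid n}c_nR(n)$. Define
$$
\phi_p(x):=\sum_{m\mid n,\ p\nmid n}c_ne(nx),
$$
so that $\|\phi_p\|_2^2\leq\Sigma$. By the spacing property in Lemma \ref{roots}(3) and the decay of the Fej\'er kernel, we have
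$$
\sum_{|n|\leq Y}(1-|n|/Y)\overline{f_\pi(n)}e(nx)\ll1
$$
for each $\pi$. Restricting a trigonometric polynomial to the frequencies divisible by a given integer amounts to averaging its translates, and so does not increase its supremum norm. It follows that $\phi_p\ll P$, and Bernstein's inequality gives $\phi_p'\ll PX^2$.

Now
$$
\Sigma=\frac1{X^2}\sum_\beta g(\beta)\sum_{\pi\in\mcal{Q},\ \pi\beta\in\mcal{W}}g(\pi)W(\pi\beta/X)\phi_p(\rho(\pi\beta)),
$$
and $O(X^2/P)$ values of $\beta$ contribute. Cauchy's inequality yields
$$
\Sigma^2\ll\frac1{PX^2}\sum_{\pi,\pi'\in\mcal{Q}}|T(\pi,\pi')|,
$$
where
$$
T(\pi,\pi')=\sum_{\beta:\ \pi\beta,\pi'\beta\in\mcal{W}}W(\pi\beta/X)W(\pi'\beta/X)\phi_p(\rho(\pi\beta))\overline{\phi_{p'}(\rho(\pi'\beta))}.
$$

Suppose that $\pi\neq\pi'$. Primitivity can be checked one prime at a time, and so the condition on $\beta$ says that $w=\pi\pi'\beta$ belongs to $\mcal{W}$. By Lemma \ref{roots}(1), the product of the last two factors is $\psi(\rho(w))$, with $\psi(x)=\phi_p(p'x)\overline{\phi_{p'}(px)}$. This has period $1/m$. It also has mean zero, since $p'n=pn'$ is impossible when $p\nmid n$. We apply Lemma \ref{equi}, at the scale $X\sqrt P$ and with $Z\ll P^2$, to each of the $pp'$ relevant classes of $w$ modulo $Dpp'$. This gives $T(\pi,\pi')\ll X^2P^{19}m^{-1/60}$.

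When $\pi=\pi'$ we apply the same lemma to $w=\pi\beta$, with $\psi=|\phi_p|^2-\|\phi_p\|_2^2$. We find that $T(\pi,\pi)\ll X^2\Sigma/P+X^2P^{19}m^{-1/60}$. Altogether
$$
\Sigma^2\ll\Sigma/P+P^{20}m^{-1/60}\ll\Sigma/P+P^{-2},
$$
whence $\Sigma\ll1/P$.
\end{proof}

We can now prove Theorem \ref{weyl}. In view of \eqref{ls} we may assume that $m$ is large. Let $j_0$ be the largest integer with $1400\exp(3j_0^2/2)\leq\log m$, so that $j_0\gg(\log\log m)^{1/2}$. For $j\geq j_0$ put
$$
\mcal{P}_j:=\{\pi\in\mcal{P}:\ j^2<\log\log p\leq3j^2/2\},\qquad L_j:=\sum_{\pi\in\mcal{P}_j}\frac1p\asymp j^2.
$$
We say that $n$ is \emph{$j$-rich} if
$$
\sum_{\pi\in\mcal{P}_j,\ p\mid n}\frac1p\geq\frac{L_j}{j^2}.
$$
A non-zero $j$-rich integer has $\gg\exp(e^{j^2})$ prime factors. If it has modulus at most $CX^2$, and $X$ is large, this forces $e^{j^2}\leq2\log\log X$.

Let $\mcal{N}_j$ be the set of multiples $n$ of $m$, with $0<|n|\leq CX^2$, for which $j$ is the least index $j\geq j_0$ such that $n$ is not $j$-rich. These sets partition our range of summation. It therefore suffices to prove that
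\begin{equation}\label{goal}
\sum_{n\in\mcal{N}_j}|f(n)|^2\ll j^{-2},
\end{equation}
uniformly in $j$, once $X$ is large in terms of $m$. If $\mcal{N}_j$ is non-empty then $e^{j^2}\leq(\log\log X)^{O(1)}$, and so all the primes and moduli below are $X^{o(1)}$.

Let $\nu_j(w)$ be the number of $\pi\in\mcal{P}_j$ dividing $w$. Counting the multiples of $\pi$ and of $\pi\pi'$ in a disc of radius $O(X)$ gives the Tur\'an--Kubilius inequality $\sum_w(\nu_j(w)-L_j)^2\ll L_jX^2$ for that disc. Write $f=f^{(0)}+f^{(1)}+f^{(2)}$, with
$$
f^{(1)}(n)=\frac1{L_j}\sum_{\pi\in\mcal{P}_j,\ p\mid n}f_\pi(n),\qquad f^{(2)}(n)=\frac1{L_j}\sum_{\pi\in\mcal{P}_j,\ p\nmid n}f_\pi(n).
$$
Then $f^{(0)}$ is the sum \eqref{deff} with the extra weight $1-\nu_j(w)/L_j$. By \eqref{ls} it contributes $O(1/L_j)$ to \eqref{goal}. Next, no element of $\mcal{N}_j$ is $j$-rich, and so Cauchy's inequality and \eqref{mult} give
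$$
\sum_{n\in\mcal{N}_j}|f^{(1)}(n)|^2\leq\frac1{j^2L_j}\sum_{\pi\in\mcal{P}_j}p\sum_{\substack{|n|\leq CX^2\\ p\mid n}}|f_\pi(n)|^2\ll j^{-2}.
$$

To handle $f^{(2)}$ we split $\mcal{P}_j$ into dyadic ranges. Lemma \ref{bil} and the triangle inequality show that
\begin{equation}\label{sparse}
\sum_{\substack{|n|\leq CX^2\\ m'\mid n}}|f^{(2)}(n)|^2\ll\exp(-e^{j^2})
\end{equation}
for any square-free $m'\leq X$, coprime to $D$, with $\log m'\geq1400\exp(3j^2/2)$. If $j=j_0$ we simply take $m'=m$.

Suppose that $j>j_0$, so that every $n\in\mcal{N}_j$ is $(j-1)$-rich. Draw $r=\lceil\exp(2j^2/3)\rceil$ elements of $\mcal{P}_{j-1}$ independently, choosing $\pi$ with probability $1/(pL_{j-1})$, and let $m'$ be the product of their norms. If they are distinct then $m'$ is admissible in \eqref{sparse}, since $\log m'\geq re^{(j-1)^2}$ and $j$ is large. For a given $n\in\mcal{N}_j$, each draw produces a new prime dividing $n$ with conditional probability at least
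$$
(j-1)^{-2}-rL_{j-1}^{-1}\exp(-e^{(j-1)^2})\geq j^{-3}.
$$
Hence $m'$ is admissible and divides $n$ with probability at least $j^{-3r}$. Taking expectations in \eqref{sparse}, we conclude that
$$
\sum_{n\in\mcal{N}_j}|f^{(2)}(n)|^2\ll j^{3r}\exp(-e^{j^2})\ll j^{-2}.
$$
This proves \eqref{goal}, and with it Theorem \ref{weyl}.

\section{Proof of Theorem \ref{main}}

Suppose that \eqref{saving} fails for the box \eqref{box}, whatever the value of $\delta$. We shall prove that $h=h_1$ is exceptional. This suffices, since the numbering of the factors is arbitrary.

There exist $\zeta\in\mu_q$ and a sequence $Y_i\to\infty$ such that $H(\x)=\zeta$ for all but $o(Y_i^2)$ vectors $\x\in\mcal{B}(Y_i)$. Given a sequence $X_i\to\infty$, call a set of primitive vectors \emph{negligible} if, for each fixed $C$, it has $o(X_i^2)$ elements of length at most $CX_i$. We choose the $X_i$ so that $X_i/Y_i$ tends to zero sufficiently slowly. Then $H=\zeta$ on $\mcal{B}$ outside a negligible set, or, as we shall say, almost everywhere.

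A property of non-zero rational vectors that is invariant under scaling is said to hold almost everywhere if it does so on primitive vectors. This notion is preserved by $GL_2(\Q)$, each element of which changes heights by a bounded factor. Finite unions of negligible sets are negligible, and no box is negligible.

Put $K=K_1$. Let $\vt=0$ if $K=\Q$, and otherwise let $\Z[\vt]$ be the ring of integers of $K$. We claim that there exist $M,D\in\N$ and $\ve>0$ such that
\begin{equation}\label{shear}
h((x_1+Mx_2+\vt x_2))=h((x_1+\vt x_2))
\end{equation}
for almost all primitive $\x$ with $D\mid x_2$ and $|x_2|<\ve|x_1|$.

To see this, fix a reduced class $c$ modulo $D_0$. Let $\mcal{T}$ be the infinite set of ratios $t=t_1/t_2$, other than the $\theta_j$, where $\bt\in\mcal{C}$ is primitive and $c\bt\equiv\ma{b}\bmod D_0$. Given an element \eqref{rel}, we apply Lemma \ref{local} with $\bt'=s\bt+(at_2,0)$, so that $\tau_j=s+a/(t-\theta_j)$. For suitable $D$ and $\ve$, the conditions
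$$
x_1\equiv c\bmod D_0,\qquad D\mid x_2,\qquad|x_2|<\ve x_1
$$
ensure that $\y\in\mcal{B}$. Under these conditions, therefore, $\prod_jh_j((x_1+\tau_jx_2))$ is almost everywhere constant. We multiply finitely many of these relations together, as directed by Lemma \ref{identity}, and obtain \eqref{shear} up to a constant factor in $\mu_q$. We may take $D_0\mid D$, and then iterate at the cost of reducing $\ve$. This removes the constant, and makes $M$ independent of $c$. Both sides of \eqref{shear} are even in $\x$, and so the claim follows.

The case $K=\Q$ is now easy. Let $a_1,a_2\equiv1\bmod DM$ be positive integers whose ratio is sufficiently close to $1$, in terms of $\ve$. There are $\gg X_i^2$ pairs of coprime positive integers $n,n'\leq X_i$, both congruent to $1$ modulo $DMa_1a_2$, with $n'/(a_1n)$ close to $1$. For some such pair, \eqref{shear} holds at both of the primitive vectors $(a_\nu n,(n'-a_\nu n)/M)$. Thus $h(a_1n)=h(n')=h(a_2n)$, and so $h(a_1)=h(a_2)$. It follows that $h$ is constant on all large integers congruent to $1$ modulo $DM$. By multiplicativity it equals $1$ on all positive integers in this class, and $h$ is exceptional.

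Henceforth $K$ is quadratic. Define a homomorphism $g:K^*\to\mu_q$ by $g(w)=\prod_\fp h(\fp)^{v_\fp(w)}$. For a split prime $p$ and $w\in K^*$, label the primes above $p$ so that $n=v_\fp(w)-v_{\bar\fp}(w)\geq0$, and put
$$
\kappa_p(w):=h(\fp^n)h(\fp)^{-n},\qquad\xi(w):=g(w)\prod_p\kappa_p(w).
$$
Then $\xi(w)=h((w))$ for primitive $w\in\fo$. Each $\kappa_p$ is a function on $K^*/\Q^*$ that is locally constant for the $p$-adic topology.

We give $\Q$, $GL_2(\Q)$ and $K^*/\Q^*$ the topology of simultaneous approximation at finitely many places. A base of neighbourhoods of $1$ in $K^*/\Q^*$ is formed by the sets
$$
V(S,\ve):=\{x_1+\vt x_2:\ |x_2|_v<\ve|x_1|_v\mbox{ for all }v\in S\},
$$
where $0<\ve<1$ and $S$ is a finite set of places containing $\infty$. A primitive element of $V(S,\ve)$ has norm coprime to the primes in $S$. For $s\in\Q$ let $u_s(x_1+\vt x_2)=x_1+sx_2+\vt x_2$, and write $u=u_M$. Then \eqref{shear} gives
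\begin{equation}\label{xi}
\xi(uw)=\xi(w)\quad\mbox{for almost all }w\in V_0=V(S,\ve_0).
\end{equation}
The quadratic forms $N(w)$ and $N(uw)$ have no common root, since $\vt-\bar\vt$ is irrational. We enlarge $S$ to contain the primes dividing their resultant, and those dividing $M\disc(K)$.

For $\al\in K^*$ put $\al'=u\al$, and consider the $\Q$-linear map
$$
b_\al(w):=u(\al w)/\al'.
$$
It fixes $1$ and has determinant $N(\al)/N(\al')$, whence
\begin{equation}\label{conj}
b_\al u_sb_\al^{-1}=u_{sN(\al')/N(\al)}.
\end{equation}
Moreover $b_\al$ depends only on $\al$ modulo $\Q^*$, and tends to $u$ as $\al\to1$. We fix $V_1=V(S,\ve_1)$ so that $V_1V_1\subset V_0$, and so that the matrices $b_\al^{\pm1}$ with $\al\in V_1$ are bounded at the places of $S$.

\begin{lem}\label{complete}
We have $\kappa_p=1$ for every split prime $p\notin S$.
\end{lem}

\begin{proof}
Let $\fp$ be either prime above $p$. By weak approximation there is a primitive $\al\in V_1$ with $v_\fp(\al')=1$. Then $p\nmid N(\al)$, and no prime of $S$ divides $N(\al\al')$. Write $b=b_\al$. Applying \eqref{xi} at $\al w$, we find that
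$$
\frac{\xi(bw)}{\xi(w)}=\frac{g(\al)}{g(\al')}\prod_{\ell}\Theta_\ell(w),\qquad\Theta_\ell(w):=\frac{\kappa_\ell(\al w)\kappa_\ell(bw)}{\kappa_\ell(w)\kappa_\ell(\al'bw)},
$$
for almost all $w\in V_1$, where $\ell$ runs over the split primes dividing $N(\al\al')$.

Put $s=MN(\al)$. By \eqref{conj}, both $u_s$ and $bu_sb^{-1}$ are integral powers of $u$. Hence
$$
\prod_\ell\Theta_\ell(u_sw)=\prod_\ell\Theta_\ell(w)
$$
for almost all $w$ in some $V(S,\ve)$. Both sides are locally constant and no box is negligible, so this holds throughout $V(S,\ve)$. We may take $w$ close to any prescribed point at $p$, and close to $1$ at the places of $S$ and at the other primes $\ell$. It follows that $\Theta_p\circ u_s=\Theta_p$. Since $s\Z$ is dense in $\Z_p$, the function $\Theta_p$ is constant on the primitive $w=x_1+\vt x_2$ with $p\nmid x_2$.

The map $w\mapsto u(\al w)$ belongs to $GL_2(\Z_p)$ and takes $1$ to $\al'$. Given $n\geq0$, choose a primitive $w_1$ with $v_\fp(w_1)=0$ and $v_{\bar\fp}(w_1)=n$. It is not proportional to $\al'$ modulo $p$. Up to scaling it is therefore $u(\al w)$ for some primitive $w$ with $p\nmid x_2$, and
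$$
\Theta_p(w)=\frac{\kappa_p(w_1/\al')}{\kappa_p(w_1)}=\frac{h(\bar\fp^{n+1})}{h(\bar\fp^n)h(\bar\fp)}.
$$
The right side is thus independent of $n$, and it is $1$ when $n=0$. The lemma follows.
\end{proof}

We call $\gamma\in GL_2(\Q)$ a \emph{symmetry} on $V$ if $g(\gamma w)=g(w)$ for almost all $w\in V$. By \eqref{xi} and Lemma \ref{complete}, the map $u$ is a symmetry on $V_0$. The next two lemmas produce many more. Let $R$ be the ring of rational numbers whose denominators contain only primes that split in $K$.

\begin{lem}\label{unip}
There is a neighbourhood $V_2$ of $1$ on which $u_s$ is a symmetry for every $s\in R$ sufficiently close to $0$.
\end{lem}

\begin{proof}
For $\al\in V_1$ we have $g(b_\al w)=g(\al/\al')g(w)$ for almost all $w\in V_1$. The maps $b_\al^{\pm1}$ fix $1$ and are bounded at $S$. Hence there exists $\ve$, independent of $\al$, such that
$$
b_\al u^{\pm1}b_\al^{-1}=u_{\pm s(\al)},\qquad s(\al):=MN(\al')/N(\al),
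$$
are symmetries on $V(S,\ve)$. The numbers $s(\al)$ are bounded at $S$.

The additive group generated by the $s(\al)$ contains $s(1)=M$. For a split prime $p\notin S$ it contains elements of arbitrarily negative $p$-adic valuation, as one sees by taking $\al$ primitive and divisible by a high power of a prime above $p$. It therefore contains $M\Z[1/p]$ for each such $p$, and so contains every $s\in R$ sufficiently close to $0$.

Write such an $s$ as a sum of terms $\pm s(\al)$. We can order the terms so that the partial sums are bounded in $\R$, independently of $s$. They are bounded at the primes of $S$ by the ultrametric inequality. Hence, if $V_2=V(S,\ve_2)$ is small enough, the corresponding shears all map $V_2$ into $V(S,\ve)$. Composing the symmetries gives the result.
\end{proof}

\begin{lem}\label{sl2}
There is a neighbourhood $V_3$ of $1$ on which every $\gamma\in SL_2(R)$ sufficiently close to $I$ is a symmetry.
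\end{lem}

\begin{proof}
Choose $\al\notin\Q$ with $\al^{-1}\in V_2$. Since $g$ is a homomorphism, $\al u_s\al^{-1}$ is a symmetry on $\al V_2$ whenever $u_s$ is a symmetry on $V_2$. With respect to the basis $1,\al$, these two families consist of upper and lower unipotent matrices, whose off-diagonal entries are fixed non-zero multiples of $s$. We work in this basis. Only finitely many primes are involved in the change of basis, and so the matrices $\gamma$ under consideration still have entries in $R$.

Write $\ma{E}^+(s)$ and $\ma{E}^-(s)$ for the upper and lower unipotent matrices with off-diagonal entry $s$. They are symmetries on the neighbourhood $V_2\cap\al V_2$ of $1$, for $s\in R$ close to $0$. Hence there exist $S'\supset S$, $\ve\in(0,1)$ and $V_3$ with the following property. Call $s\in R$ \emph{small} if $|s|_v<\ve$ for all $v\in S'$. Then any product of four matrices $\ma{E}^\pm(s)$ with small parameters is a symmetry on $V_3$.

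Fix a non-zero $c_0\in R$ which is a unit at all inert primes outside $S'$, and has $|c_0|_v<\ve/3$ for $v\in S'$. One may take a high power of the product of the primes in $S'$, divided by a suitable power of a split prime outside $S'$. Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be close to $I$, and let $a_1\in\N$ be the part of $a$ composed of inert primes outside $S'$. Then $c$ is a unit modulo $a_1$. By the prime number theorem for progressions, there are primes $p,p'\notin S'$, both congruent to $1$ modulo $\disc(K)$ and hence split, such that
$$
p\equiv c/c_0\bmod a_1,\qquad p'\equiv1\bmod a_1,\qquad 1/2<p/p'<2.
$$
Put $c_1=c_0p/p'$, $s=(c_1-c)/a$ and $d_1=d+sb$. A direct calculation gives
$$
\gamma=\ma{E}^-(-s)\,\ma{E}^+\Big(\frac{a-1}{c_1}\Big)\,\ma{E}^-(c_1)\,\ma{E}^+\Big(\frac{d_1-1}{c_1}\Big).
$$
All four parameters are integral at the inert primes outside $S'$. For $v\in S'$ we have $|c_0|_v/2\leq|c_1|_v\leq2|c_0|_v$. The parameters are therefore small once $\gamma$ is sufficiently close to $I$.
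\end{proof}

We are now in a position to apply Theorem \ref{weyl}. Let $D$ be divisible by high powers of all the primes in $S$, and of all those involved in Lemma \ref{sl2}. Let $W\geq0$ be supported very close to $1\in K_\R$, and equal to $1$ on an open neighbourhood $\mcal{O}$ of $1$. Let $\delta>0$ be small and let $\ell\nmid D$ be a large split prime. We take $X=X_i$, and recall the function $\eta$ from the proof of Lemma \ref{equi}. Its Fourier transform satisfies $\hat\eta(0)=1$ and $0\leq\hat\eta(x)\ll(1+|x|)^{-2}$. By Poisson summation, the quantity
$$
J(g):=\sum_{\ell\mid n}\hat\eta(\delta n/X^2)|f(n)|^2
$$
is equal to
$$
\frac1{\ell\delta X^2}\sum_{w,w'\in\mcal{W}}g(w')\overline{g(w)}\,W\Big(\frac wX\Big)W\Big(\frac{w'}X\Big)\sum_{j\in\Z}\eta\Big(\frac{X^2}\delta\Big(\rho(w')-\rho(w)-\frac j\ell\Big)\Big).
$$
By Lemma \ref{roots}(2), every pair that contributes has $w'=\gamma w$, where $\gamma\equiv I\bmod D$ has determinant $1$, has entries in $\ell^{-1}\Z\subset R$, and is close to $I$ over $\R$. We can choose $D$, $W$ and $\delta$, independently of $\ell$, so that $w\in V_3$ and Lemma \ref{sl2} applies to $\gamma$. For fixed $\ell$ only finitely many $\gamma$ occur. Hence $g(w')=g(w)$ for all but $o(X^2)$ of these pairs, as $i\to\infty$. Writing $f_0=X^{-2}\sum_{w\in\mcal{W}}W(w/X)\asymp1$, we deduce that
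$$
J(g)=J(1)+o(1)\geq f_0^2+o(1).
$$

On the other hand, \eqref{ls} shows that the terms with $|n|>CX^2$ contribute $O(1/C)$ to $J(g)$, uniformly in $\ell$. Theorem \ref{weyl} therefore gives
$$
J(g)\leq|f(0)|^2+O(1/C)+O_C\big((\log\log\ell)^{-1/2}\big)+o(1).
$$
We let $i$, then $\ell$, and then $C$ tend to infinity, and conclude that $|f(0)|=f_0+o(1)$. Since $g$ takes values in $\mu_q$, it takes a single value on all but $o(X_i^2)$ elements of $\mcal{W}\cap X_i\mcal{O}$.

Suppose that $\al_1,\al_2\in\mcal{W}$ and $\al_1/\al_2\in\mcal{O}$. There are $\gg X_i^2$ primitive $\beta\equiv1\bmod DN(\al_1\al_2)$ for which $\al_1\beta$ and $\al_2\beta$ both lie in $X_i\mcal{O}$, and these two products belong to $\mcal{W}$. It follows that $g(\al_1)=g(\al_2)$.

Finally, let $\al\in\mcal{W}$ be totally positive. It lies in the identity component of $K_\R^*$, and so there is a chain $1=z_0,z_1,\ldots,z_r=\al$ with $z_\nu/z_{\nu-1}\in\mcal{O}$. For large $Y$ and $0\leq\nu<r$, choose $\al_\nu\in\mcal{W}$ with $\al_\nu/Y$ very close to $z_\nu$, and with $\al_0\equiv1\bmod N(\al)$. Then $\al_r=\al\al_0$ also belongs to $\mcal{W}$. The previous paragraph gives $g(\al_0)=g(\al_1)=\cdots=g(\al_r)$, whence $g(\al)=1$. Since $\al$ is coprime to the primes in $S$, Lemma \ref{complete} shows that $h((\al))=g(\al)=1$. Thus $h$ is exceptional, and Theorem \ref{main} is proved.

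\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo, Prime values of linear forms and a quadratic form: one proof and two arithmetic applications. arXiv:2611.16062, 2026.

\bibitem{BB} R. de la Bret\`eche and T.D. Browning, Sums of arithmetic functions over values of binary forms. {\em Acta Arith.} {\bf 125} (2006), 291--304.

\bibitem{CFMRS} J. Cassaigne, S. Ferenczi, C. Mauduit, J. Rivat and A. S\'ark\"ozy, On finite pseudorandom binary sequences IV: the Liouville function, II. {\em Acta Arith.} {\bf 95} (2000), 343--359.

\bibitem{chowla} S. Chowla, {\em The Riemann hypothesis and Hilbert's tenth problem}. Gordon and Breach, 1965.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points. {\em Invent. Math.} {\bf 144} (2001), 327--351.

\bibitem{daniel} S. Daniel, On the divisor-sum problem for binary forms. {\em J. Reine Angew. Math.} {\bf 507} (1999), 107--129.

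\bibitem{desj} J. Desjardins, On the variation of the root number in families of elliptic curves. {\em J. London Math. Soc.} {\bf 99} (2019), 295--331.

\bibitem{DD} T. Dokchitser and V. Dokchitser, On the Birch--Swinnerton-Dyer quotients modulo squares. {\em Ann. of Math.} {\bf 172} (2010), 567--596.

\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications. {\em J. Amer. Math. Soc.} {\bf 30} (2017), 67--157.

\bibitem{FKM} N. Frantzikinakis, O. Klurman and J. Moreira, Partition regularity of generalized Pythagorean pairs. arXiv:2407.08360, 2024.

\bibitem{GJ} S. Gelbart and H. Jacquet, A relation between automorphic representations of $GL(2)$ and $GL(3)$. {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 11} (1978), 471--542.

\bibitem{greaves} G. Greaves, On the divisor-sum problem for binary cubic forms. {\em Acta Arith.} {\bf 17} (1970), 1--28.

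\bibitem{GT} B. Green and T. Tao, Linear equations in primes. {\em Ann. of Math.} {\bf 171} (2010), 1753--1850.

\bibitem{GT2} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences. {\em Ann. of Math.} {\bf 175} (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm. {\em Ann. of Math.} {\bf 176} (2012), 1231--1372.

\bibitem{h1} H.A. Helfgott, The parity problem for reducible cubic forms. {\em J. London Math. Soc.} {\bf 73} (2006), 415--435.

\bibitem{h2} H.A. Helfgott, The parity problem for irreducible cubic forms. arXiv:math/0501177, 2005.

\bibitem{h3} H.A. Helfgott, On the behaviour of root numbers in families of elliptic curves. arXiv:math/0408141, 2004.

\bibitem{katai} I. K\'atai, A remark on a theorem of H. Daboussi. {\em Acta Math. Hungar.} {\bf 47} (1986), 223--225.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, Multiplicative functions in short intervals. {\em Ann. of Math.} {\bf 183} (2016), 1015--1056.

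\bibitem{nair} M. Nair, Multiplicative functions of polynomial values in short intervals. {\em Acta Arith.} {\bf 62} (1992), 257--269.

\bibitem{rohr} D.E. Rohrlich, Variation of the root number in families of elliptic curves. {\em Compositio Math.} {\bf 87} (1993), 119--151.

\bibitem{T} J. Ter\"av\"ainen, On the Liouville function at polynomial arguments. {\em Amer. J. Math.} {\bf 146} (2024), 1115--1167.

\bibitem{vas} L.N. Vaserstein, On the group $SL_2$ over Dedekind rings of arithmetic type. {\em Mat. Sb.} {\bf 89} (1972), 313--322.

\end{thebibliography}
\end{document}
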